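\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[left=1in,top=1in,right=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bM}{\mathbb M}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\bT}{\mathbf T}
\newcommand{\sh}{\mathsf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Hyperbolic 3-manifolds and strongly 1-bounded subfactors of free group factors}
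\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the von Neumann algebra of every cocompact lattice in $\PSL_2(\bC)$ embeds in the free group factor $L(\bF_2)$. Thus $L(\bF_2)$ contains the factor of every closed hyperbolic $3$-manifold group, although these groups are not treeable and their factors are strongly $1$-bounded. The proof constructs operator norm approximate representations from a virtual fibration and the complementary series. It then removes their error by a free stochastic form of convex integration on hyperbolic space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

All von Neumann algebras in this paper carry a faithful normal tracial state $\tau$, and all embeddings are unital and preserve it. Voiculescu's free entropy \cite{Voi96} studies such an algebra by counting its matrix approximations. Out of this theory came Jung's notion of strong $1$-boundedness \cite{Jung} and Hayes's $1$-bounded entropy $h$ \cite{Hayes18}, which is less than $\infty$ exactly for the strongly $1$-bounded algebras. Free group factors have $h=\infty$. On the other side lie the factors with Property (T), by a theorem of Hayes, Jekel and Kunnawalkam Elayavalli \cite{HJKE}, and the factors of finitely presented sofic groups with $\beta_1^{(2)}=0$, by a theorem of Shlyakhtenko \cite{Shl21}.

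A central use of these ideas has been to describe the subalgebras of $L(\bF_2)$. Its nonamenable subfactors resemble free group factors in many ways. They are solid \cite{Ozawa}, they have no Cartan subalgebra \cite{OP}, and by the solution of the Peterson--Thom conjecture they have positive $1$-bounded entropy \cite{Hayes22,BC,BoC}. It is natural to ask how far this resemblance goes, and in particular which groups $G$ satisfy $L(G)\hookrightarrow L(\bF_2)$.

Several recent results bear on this question. The free group factors are now known to be isomorphic to one another \cite{OAI}. Shlyakhtenko showed that the factors of closed surface groups of genus at least $2$ are free group factors \cite{ShlF}, which completes the picture for lattices in $\PSL_2(\mathbb R)$; see \cite{Limit} for limit groups. He also found a finitely generated group with $\beta_1^{(2)}=0$ whose factor is $L(\bF_2)$, and observed that no finitely presented sofic group can have these two properties \cite{ShlB}. These results identify $L(G)$ with a free group factor, so they cannot reach lattices in $\PSL_2(\bC)$, whose factors are strongly $1$-bounded. We show that the cocompact lattices embed nonetheless.

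\begin{thm}\label{thm:main}
If $G$ is a cocompact lattice in $\PSL_2(\bC)$, then $L(G)$ embeds in $L(\bF_2)$. In particular, this holds for the fundamental group of every closed orientable hyperbolic $3$-manifold.
\end{thm}

Nothing of the kind happens for groups or for measured equivalence relations. A closed hyperbolic $3$-manifold group has cohomological dimension $3$, and it may have no nontrivial action on a tree. Since it is nonamenable and has $\beta_1^{(2)}=0$, none of its free probability measure preserving actions is treeable \cite[Proposition 6.10]{Gab}. By Theorem \ref{thm:main}, every structural property of $L(\bF_2)$ that passes to subfactors also holds for $L(G)$.

The proof has two independent parts, both phrased in terms of gradings (see Section \ref{sec:graded}). A $G$-grading of $M$ is a family of subspaces $M_g$ with $M_gM_{g'}\subseteq M_{gg'}$ and $\tau(M_g)=0$ for $g\neq e$. Given a finite presentation of $G$ with generating set $S$, a \emph{graded $\eps$-representation} is a family of unitaries $v_s\in M_s$, $s\in S$, satisfying each relation up to $\eps$ in operator norm. When $\eps=0$, such a family generates a copy of $L(G)$.

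\begin{prop}\label{prop:approx}
Let $G=\pi\rtimes\bZ$ be the fundamental group of a closed orientable hyperbolic $3$-manifold that fibers over the circle, with fiber group $\pi$. Grade $M=L(\pi*\bZ)$ by the natural surjection $\pi*\bZ\to G$. Then for every $\eps>0$, some matrix algebra over $M$ contains a graded $\eps$-representation of $G$.
\end{prop}

\begin{prop}\label{prop:correct}
Let $G$ be a torsion-free cocompact lattice in $\PSL_2(\bC)$, with a fixed finite presentation. There is $\eps>0$ such that whenever a $G$-graded algebra $M$ contains a graded $\eps$-representation, $L(G)$ embeds in $(M\oplus\overline M)*L(\bF_\infty)$.
\end{prop}

Here $\overline M$ is the complex conjugate algebra, and the two summands have equal trace. We record two consequences of Theorem \ref{thm:main}.

\begin{cor}\label{cor:groups}
$L(G)$ embeds in $L(\bF_2)$ if $G$ is a convex cocompact Kleinian group, or if $G$ is the fundamental group of a closed orientable $3$-manifold and does not contain $\bZ^2$.
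\end{cor}

\begin{cor}\label{cor:entropy}
If $G$ is a cocompact lattice in $\PSL_2(\bC)$, then $L(G)$ is a nonamenable subfactor of $L(\bF_2)$ with $0<h(L(G))<\infty$. Hence it has trivial fundamental group and is not an interpolated free group factor.
\end{cor}

\subsection{Discussion of Theorem \ref{thm:main}}

For Proposition \ref{prop:approx}, we view a representation of $\pi$ as a flat bundle on the infinite cyclic cover. To descend to a compact quotient, we must turn this bundle into a translate of itself while creating little curvature. We take many copies of the bundle and replace them one at a time, with the other copies serving as a reservoir. The replacement combines Berg's shifting technique \cite{Berg} with the complementary series homotopy from Kasparov's work on the Lorentz groups \cite{Kas}. It is in the spirit of the stable uniqueness theorems for $C^*$-algebras \cite{DE}.

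Proposition \ref{prop:correct} concerns a connection $A$ on $\mathbb H^3$ with small curvature $F$. Newton's method is not available, because $0$ lies in the spectrum of the Laplacian on $1$-forms. We make use of the almost closed forms that cause this failure. We add to $A$ a free noise $a$ made of such forms, chosen so that the It\^o term $a\wedge a$ cancels the part of $F$ that Newton's method cannot remove. Cancelling an error by the mean of a quadratic term is Nash's idea \cite{Nash}, and its martingale form is reminiscent of Subag's Hessian descent \cite{Subag}. The integration of cocycles by free stochastic differential equations is due to Dabrowski \cite{Dab}; see \cite{ShlB} for $\ell^2$-cocycles of finitely presented groups. Our groups have only inner $\ell^2$-cocycles, so the noise itself creates curvature. This new curvature is controlled by the bound on the area of hyperbolic triangles and by an energy estimate for harmonic functions (Lemma \ref{lem:waves}).

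We do not treat lattices with cusps, because the construction in Section \ref{sec:approx} gives no control of the curvature deep in a cusp. We also do not compute $h(L(G))$, and we leave open the question from \cite{HJKE} of whether a factor with Property (T) can have positive $1$-bounded entropy.

\subsection{Organization of the paper}

Section \ref{sec:background} collects the results we quote and sets up gradings, connections and stochastic integrals. Propositions \ref{prop:approx} and \ref{prop:correct} are proved in Sections \ref{sec:approx} and \ref{sec:correct}. Section \ref{sec:end} deduces Theorem \ref{thm:main} and its corollaries.

\section{Background}\label{sec:background}

\subsection{Free group factors and $1$-bounded entropy}\label{sec:facts}

We use the following results.
\begin{enumerate}[1.]
\item\label{f:amp} $\bM_k(L(\bF_\infty))\cong L(\bF_\infty)$ for all $k$ \cite{Voi90}. Thus the class of algebras that embed in $L(\bF_\infty)$ is closed under matrix amplification and under countable free products.
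\item\label{f:surface} If $\pi$ is the fundamental group of a closed orientable surface of genus $g\ge2$, then $L(\pi)\cong L(\bF_{2g-1})$ \cite{ShlF}.
\item\label{f:PT} Every nonamenable subfactor $Q\subseteq L(\bF_2)$ satisfies $h(Q)\ge h(Q:L(\bF_2))>0$ \cite{Hayes22,BC,BoC}.
\item\label{f:finite} If $G$ is infinite, finitely presented and sofic, and $\beta_1^{(2)}(G)=0$, then $h(L(G))<\infty$ \cite{Shl21}.
\item\label{f:scale} Every $\mathrm{II}_1$ factor $Q$ satisfies $h(Q^t)=t^{-2}h(Q)$ \cite[Proposition 1.3]{HJKE}.
\end{enumerate}

\subsection{Graded von Neumann algebras}\label{sec:graded}

A \emph{$G$-grading} of $M$ consists of weakly closed subspaces $M_g$, $g\in G$, with weakly dense span, such that
\[
1\in M_e,\qquad M_gM_{g'}\subseteq M_{gg'},\qquad M_g^*=M_{g^{-1}},\qquad \tau(M_g)=0\ \text{ for }g\ne e.
\]
Elements of $M_g$, and matrices with entries in $M_g$, are said to have \emph{degree} $g$. We write $N=M_e$. A homomorphism $\Gamma\to G$ grades $L(\Gamma)$. A grading of $M$ induces gradings of $\bM_k(M)$, of $M\oplus\overline M$, and of any free product $M*Q$, where $Q$ is placed in degree $e$. A change of finite presentation affects graded $\eps$-representations only by multiplying $\eps$ by a constant.

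\subsection{Connections on hyperbolic space}

Let $X=\mathbb H^3$, and let $G$ be a torsion-free cocompact lattice in $\PSL_2(\bC)$. A \emph{connection} is a norm-smooth $1$-form $A$ on $X$ with skew-adjoint values in $N$. Its curvature is $F=dA+A\wedge A$. Norms of forms are suprema of operator norms over unit vectors. Let $T(y,y')\in\cU(N)$ be the parallel transport of $d+A$ from $y'$ to $y$ along the geodesic.

The \emph{radial gauge at $y$} is the trivialization given by the unitaries $T(y,\cdot)$, and we mark objects expressed in it by a superscript $y$. If $r$ is the distance from $y$, then $A^y$ is the integral of $F^y$ against Jacobi fields along rays. Therefore
\begin{equation}\label{eq:radial}
A^y(\partial_r)=0,\qquad \norm{A^y}\le \norm F\tanh(r/2).
\end{equation}
The same formula bounds the holonomy of a geodesic triangle in terms of its area:
\begin{equation}\label{eq:triangle}
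\norm{T(x,y)T(y,z)T(z,x)-1}\le \norm F\min(\pi,d(y,z)).
\end{equation}

A \emph{$G$-connection over $M$} is a connection together with smooth maps $g_\gamma\colon X\to M_\gamma$, $\gamma\in G$, taking unitary values, such that
\[
g_{\gamma\gamma'}(y)=g_\gamma(\gamma'y)g_{\gamma'}(y),\qquad T(\gamma y,\gamma y')=g_\gamma(y)T(y,y')g_\gamma(y')^*.
\]
A form $a$ is \emph{equivariant} if $\gamma^*a=g_\gamma ag_\gamma^*$ for all $\gamma$. Adding an equivariant skew-adjoint $N$-valued $1$-form to $A$ gives another $G$-connection, with the same maps $g_\gamma$. The next lemma is the usual construction of almost flat bundles \cite{CGM}, with attention paid to degrees.

\begin{lemm}\label{lem:smooth}
There is $C$, depending only on $G$ and its presentation, such that for small $\eps$ every graded $\eps$-representation in $M$ yields a $G$-connection over $M\oplus\overline M$ with $\norm F\le C\eps$ and $\tau(A)=0$.
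\end{lemm}

\begin{proof}
By choosing words, extend $v$ to unitaries $v_\gamma\in M_\gamma$ with $v_e=1$ and $v_{\gamma^{-1}}=v_\gamma^*$. Choose a real $\phi\in C_c^\infty(X)$ whose translates $\phi_\gamma=\phi\circ\gamma^{-1}$ satisfy $\sum_\gamma\phi_\gamma^2=1$. Put
\[
p=(\phi_\gamma\phi_{\gamma'}v_{\gamma^{-1}\gamma'})_{\gamma,\gamma'\in G}.
\]
Near a point where $\phi_{\gamma_0}\neq0$, the column $\eta=(\phi_\gamma v_{\gamma^{-1}\gamma_0})_\gamma$ satisfies $\eta^*\eta=1$, and $p=\eta\eta^*+O(\eps)$ in $C^1$. The estimate is uniform by cocompactness. The same estimate then holds for the spectral projection $P$ of $p$ near $1$. The Grassmann connection of $\eta\eta^*$ is flat, since $\eta$ is a real vector multiplied by a constant diagonal unitary. So the Grassmann connection of $P$ has curvature $O(\eps)$.

Call a column $\zeta$ homogeneous if $\zeta_\gamma\in M_{\gamma^{-1}}$ for all $\gamma$. Both $P$ and its parallel transport preserve homogeneous columns. At a base point, $\zeta=P\eta(\eta^*P\eta)^{-1/2}v_{\gamma_0}^*$ is homogeneous, with $\zeta^*\zeta=1$ and $\zeta\zeta^*=P$. Extend it to $X$ by radial parallel transport. If $\lambda_\gamma$ denotes the shift of indices, then $P(\gamma y)=\lambda_\gamma P(y)\lambda_\gamma^*$. Hence $A=\zeta^*d\zeta$ and $g_\gamma(y)=\zeta(\gamma y)^*\lambda_\gamma\zeta(y)$ form a $G$-connection over $M$. Finally, $\tau(A)$ is purely imaginary, so $A\oplus\overline A$ has trace zero.
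\end{proof}

\subsection{Free stochastic integrals}

Fix a $G$-connection over $M$ and a relatively compact fundamental domain $D\subseteq X$. Let $dW_t(x)$, for $x\in D$ and $t\ge0$, be a free white noise with values in $T_xX$, free from $M$. We multiply it by $\sqrt{-1}$ to make it skew-adjoint. It generates a copy of $L(\bF_\infty)$, which we place in degree $e$. Extend it to $X$ by
\[
dW_t(\gamma x)=g_\gamma(x)\,(d\gamma\cdot dW_t(x))\,g_\gamma(x)^*.
\]
The trace vanishes in degrees other than $e$, so distinct translates of $D$ do not interact in the free It\^o formula \cite{BS}. Thus, for adapted $c$ of degree $e$, the components in an orthonormal frame satisfy
\begin{equation}\label{eq:ito}
dW_{t,i}(x)\,c\,dW_{t,j}(x')=-\delta_{ij}\,\delta(x-x')\,\tau(c)\,dt .
\end{equation}

A \emph{kernel} is a compactly supported square integrable vector field $U$ on $X$ with coefficients in the projective tensor product $N\widehat\otimes N^{\mathrm{op}}$. For stochastic integrals, $N$ is enlarged to include the past of the noise. We write $(a\otimes b)\#c=acb$ and $U\#dW=\int_X\sum_iU_i(x)\#dW_i(x)\,dx$. We use the two norms
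\[
\norm U_\wedge=\Big(\int\sum_i\norm{U_i(x)}_{N\widehat\otimes N^{\mathrm{op}}}^2dx\Big)^{1/2},\qquad
\tn U=\Big\lVert\int\sum_iU_i(x)U_i(x)^*dx\Big\rVert_{N\overline\otimes N^{\mathrm{op}}}^{1/2}\le\norm U_\wedge .
\]
The It\^o bracket is defined by $(U\#dW)(U'\#dW)=\ang{U,U'}\,dt$, and $\norm{\ang{U,U'}}\le\norm U_\wedge\norm{U'}_\wedge$. We need the following version of the Burkholder--Gundy inequality of Biane and Speicher \cite{BS}.

\begin{lemm}\label{lem:BG}
Let $U_t$ be adapted kernels, piecewise continuous in $t$, with $U_t\#dW$ skew-adjoint and $\tn{U_t}^2\le v(t)$. Then $\norm{\int_0^{t}U_u\#dW_u}\le2(\int_0^{t}v)^{1/2}$.
\end{lemm}

\begin{proof}
Let $Z_t$ be $\pm\sqrt{-1}$ times the integral. For $a,b\ge0$ of degree $e$, \eqref{eq:ito} gives
\[
\tau(a\,dZ\,b\,dZ)=(\tau\otimes\tau)\Big((a\otimes b)\int\sum_iU_iU_i^*\Big)dt\le v\,\tau(a)\tau(b)\,dt.
\]
By the It\^o formula, $m_t(r)=\tau(e^{rZ_t})$ therefore satisfies $\partial_tm_t(r)\le \frac{vr}2\int_0^rm_t(u)m_t(r-u)\,du$. Fix $z_0,R>0$, and put $z(t)=z_0+z_0^{-1}\int_0^tv$ and $\Phi(t)=\int_0^Rm_t(r)e^{-rz(t)}dr$. Then
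\[
\Phi'\le v\,(\Phi-z_0^{-1})\int_0^Rr\,m_t(r)e^{-rz(t)}dr .
\]
Since $\Phi(0)<z_0^{-1}$, we have $\Phi\le z_0^{-1}$ at all times. Letting $R\to\infty$ gives $Z_t\le z(t)$. Now optimize over $z_0$.
\end{proof}

\section{Proof of Proposition \ref{prop:approx}}\label{sec:approx}

Let $S_\pi$ be the standard generating set of $\pi$, let $t$ generate $\bZ$, and put $\alpha(g)=tgt^{-1}$. We present $G$ with generators $S=S_\pi\cup\{t\}$, the surface relator, and the relators $tst^{-1}\alpha(s)^{-1}$ for $s\in S_\pi$. Here $\alpha(s)$ is written as a word in $S_\pi$. In this section, implied constants depend only on this presentation.

Let $w\colon\pi\to\cU(M)$ and $u\in M_t$ come from the two free factors of $\pi*\bZ$. The kernel of $\pi*\bZ\to G$ is a nonabelian free group by the Kurosh theorem, so $N$ is a $\mathrm{II}_1$ factor.

A \emph{bundle} $E$ of rank $d$ on a right $G$-set assigns a unitary $E(y,s)\in\bM_d(M)$ of degree $s$ to each edge $(y,s)$, which runs from $y$ to $ys$. For a word $\omega$, let $E(y,\omega)$ be the product of the labels along the corresponding path, with adjoints on edges traversed backwards. The bundle is \emph{$\delta$-flat} if $\norm{E(y,\omega)-1}\le\delta$ for all $y$ and all relators $\omega$, and \emph{flat} if this holds with $\delta=0$. We use the same terms for $\pi$-sets and for subgraphs. On a finite $G$-set, an $\eps$-flat bundle gives the graded $\eps$-representation $v_s=\sum_ye_{y,ys}\otimes E(y,s)$.

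\subsection{A path of approximate representations}

The first lemma creates an almost invariant vector in the regular representation by slowly varying perturbations of finite rank. Let $\lambda$ be the left regular representation of $G$ on $\ell^2(G)\otimes\bC^q$. For $B\subseteq G$, put $\cH_B=\ell^2(B)\otimes\bC^q$.

\begin{lemm}\label{lem:path}
For every $\eps>0$ there are integers $L,q$, a finite set $B\subseteq G$, a unit vector $\xi\in\cH_B$, and unitaries $v_j(s)$, for $0\le j\le L$ and $s\in S$, that equal the identity on $\cH_B^\perp$ and satisfy:
\begin{enumerate}[(i)]
\item $v_0(s)=1$ and $\norm{v_j(s)-v_{j-1}(s)}\le\eps$;
\item for each $j$, the unitaries $v_j(s)\lambda(s)$ satisfy the relations of $G$ up to $\eps$;
\item $\norm{v_L(s)\lambda(s)\xi-\xi}\le\eps$.
\end{enumerate}
\end{lemm}

\begin{proof}
We recall the spherical representations $\pi_\sigma$, $0\le\sigma<1$, of $\PSL_2(\bC)$ \cite{Naimark}. They act on $L^2(S^2)$, with $SO(3)$ acting by rotations. The infinitesimal translation in the direction $e$ acts by
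\[
\sum_{\ell\ge0}\sqrt{(\ell+1)^2-\sigma^2}\,\big(P_\ell\theta_eP_{\ell+1}-P_{\ell+1}\theta_eP_\ell\big).
\]
Here $P_\ell$ is the projection onto spherical harmonics of degree $\ell$, and $\theta_e$ is multiplication by $\ang{\theta,e}$. The representation $\pi_0$ is the quasi-regular representation, so it is tempered. The others form the complementary series.

The displayed operator differs from its value at $\sigma=0$ by a compact operator, which is norm-continuous in $\sigma\in[0,1]$. By Duhamel's formula and the Cartan decomposition, the same is true of $\pi_\sigma(g)-\pi_0(g)$ for each $g$. The norm limit $\pi_1$ is a unitary representation that fixes the constants.

Let $\lambda^\infty$ be the regular representation of $G$ with infinite multiplicity. It weakly contains $\pi_0|_G$. By Voiculescu's theorem \cite{Voi76}, there is a unitary $V$ such that $V(\pi_0\oplus\lambda^\infty)(s)V^*-\lambda^\infty(s)$ is compact and of norm less than $\eps/2$ for all $s\in S$. Put $\rho_0=\lambda^\infty$ and $\rho_j=V(\pi_{\sigma_j}\oplus\lambda^\infty)V^*$, for a fine subdivision $0=\sigma_1<\dots<\sigma_L=1$. The unitaries $\rho_j(s)\lambda^\infty(s)^*$ are compact perturbations of $1$. So for large $B$ and $q$ they are approximated in norm by unitaries that equal the identity on $\cH_B^\perp$. Let $\xi$ approximate an invariant unit vector of $\rho_L$.
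\end{proof}

\subsection{Bundles on surfaces}

Next we show that any two flat bundles on a large cover of the fiber can be joined through almost flat ones. We use the following fact \cite{Handelman,Schroder}. In a von Neumann algebra of type $\mathrm{II}_1$, a norm-continuous loop $U$ of unitaries is null-homotopic exactly when its center-valued winding number vanishes. For a piecewise smooth loop, this number is the center-valued trace of $\oint U^*dU$.

\begin{lemm}\label{lem:loop}
For every $\delta>0$ there is $n_0$ with the following property. Let $n\ge n_0$, and let $U\colon[0,1]\to\cU(N)$ be piecewise smooth, with $U(0)=U(1)=1$ and $\tau(U^*U')=0$. Then $U=P_1\cdots P_n$, where $P_i\colon[0,1]\to\cU(N)$ satisfy $\norm{P_i-1}\le\delta$ and $P_i(0)=P_i(1)=1$. The $P_i$ have a modulus of continuity that depends only on the Lipschitz constant of $U$.
\end{lemm}

\begin{proof}
Let $\mathcal L$ be the set of piecewise smooth $7$-Lipschitz maps $\partial[0,1]^2\to\cU(N)$ with winding number zero. Together they form one Lipschitz loop in $\ell^\infty(\mathcal L,N)$, whose center-valued winding number vanishes. So all members of $\mathcal L$ extend to $[0,1]^2$ with a common modulus of continuity.

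Every unitary in $N$ has the form $e^{ih}$ with $\norm h\le2\pi$ and $\tau(h)=0$. To see this, take a logarithm with spectrum in $[0,2\pi]$ and subtract $2\pi$ times a commuting projection of the appropriate trace. Divide $[0,1]$ into equal intervals, with endpoints $x_j$, so that $U$ becomes $1$-Lipschitz when each interval is rescaled to unit length. Write $U(x_j)=e^{ih_j}$ as above, with $h_j=0$ at $0$ and $1$.

On the boundary of $[x_j,x_{j+1}]\times[0,1]$, prescribe $1$ on the bottom, $U$ on the top, and $r\mapsto e^{irh_j}$ and $r\mapsto e^{irh_{j+1}}$ on the sides. After rescaling, this is a member of $\mathcal L$. The extensions fit together to give a map $c(x,r)$ on $[0,1]^2$, whose modulus of continuity in $r$ does not depend on $U$. Put $P_i(x)=c(x,\frac{i-1}n)^*c(x,\frac in)$.
\end{proof}

\begin{lemm}\label{lem:chain}
Let $\delta>0$, and let $\Sigma$ be a transitive $\pi$-set of finite size $n\ge n_0(\delta)$. There is $m\geq 2$, depending only on $\Sigma$ and $\delta$, such that any two flat bundles of rank one on $\Sigma$ are the ends of a sequence $E^0,\dots,E^m$ of $\delta$-flat bundles of rank one with $\norm{E^i(y,s)-E^{i-1}(y,s)}\le\delta$ for all $i,y,s$.
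\end{lemm}

\begin{proof}
The set $\Sigma$ is the vertex set of a closed orientable surface with $n$ faces. Glue the faces along a spanning tree of the dual graph to form a disc. Call the $n-1$ glued edges \emph{chords}. Every other edge occurs twice on the boundary of the disc, with opposite orientations.

Fix a base vertex on the boundary, and remove leaf faces one at a time, always keeping the base vertex. This writes the boundary loop as a product $\ell_1\cdots\ell_n$ of conjugates of face boundaries. Suppose that the boundary edges are labelled, with total holonomy $U\in\cU(N)$, and that $U=P_1\cdots P_n$ with $P_i\in\cU(N)$. Then we can solve for the labels of the chords, in the order of removal, so that $\ell_i$ has holonomy $P_i$. The solution is unique and has the correct degrees. It is given by fixed words in the boundary labels and the $P_i$.

The two given labels of a boundary edge have the same degree, so they are $E$ and $Ee^{ih}$ for some $h\in N$ with $\norm h\le\pi$. Join them by $Ee^{ixh}$, $0\le x\le1$. The resulting boundary holonomy $U(x)$ is a loop at $1$ whose Lipschitz constant is bounded in terms of $\Sigma$. Moreover $\tau(U^*U')=0$, since each edge occurs once in each direction. Lemma \ref{lem:loop} now gives a path of $\delta$-flat bundles between the given ones. Its modulus of continuity depends only on $\Sigma$, and we subdivide it.
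\end{proof}

\subsection{Exchanging a summand}

Let $\pi_1\le\pi$ be a characteristic subgroup of finite index, and put $Y=\pi_1\backslash G$. The map $G\to\bZ$ defines a height function $\hgt\colon Y\to\bZ$. Each level of $Y$ is isomorphic to $\pi_1\backslash\pi$ as a $\pi$-set. Call a bundle of rank one on $Y$ \emph{standard} if it is flat and all its $t$-edges have the label $u$.

\begin{lemm}\label{lem:swap}
For every $\eps>0$, one can choose $\pi_1$ and integers $\Lambda,d$ so that the following holds. Let $h_0\in\bZ$, let $W,W'$ be standard bundles, and let $R$ be a direct sum of $d-1$ standard bundles. Then there is an $O(\eps)$-flat bundle of rank $d$ on $Y$ that equals $R\oplus W$ at heights $\le h_0-\Lambda$ and equals $R\oplus W'$ at heights $\ge h_0+\Lambda$.
\end{lemm}

\begin{proof}
\emph{Step 1. Choice of parameters.} Take $L,q,B,\xi,v_j$ from Lemma \ref{lem:path}. Let $\ell$ be the maximal length of a relator, and let $B'$ be the product of the ball of radius $\ell$ in $G$ with $B$. Fix words of length at most $\varrho$ for the elements of $B'$. Put $\Lambda=L+\varrho+2$, and call $\{y:|\hgt y-h_0|\le\Lambda\}$ the \emph{slab}.

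A bundle $E$ of rank one on the level $h_0$ extends to the slab as follows. For $y_0$ of height $h_0$ and $s\in S_\pi$, put
\[
E(y_0t^j,t)=u,\qquad E(y_0t^j,s)=u^{-j}E(y_0,\omega_{j,s})u^j,
\]
where $\omega_{j,s}$ is a fixed word in $S_\pi$ representing $\alpha^j(s)$, and $\omega_{0,s}=s$. There is $\delta\in(0,\eps]$, independent of $\pi_1$ and $h_0$, with the following property. If $E$ is $\delta$-flat on the level, then every path in the slab of length at most $\ell+2\varrho$ whose label is trivial in $G$ has holonomy within $\eps$ of $1$.

By residual finiteness, choose $\pi_1$ of index $n\ge n_0(\delta)$ so that $B'$ injects into $G/\pi_1$. Take $m$ from Lemma \ref{lem:chain}, and put $d=1+(2\Lambda+1)nq(m-1)$.

\emph{Step 2. Embedding the intermediate bundles in $R$.} Join the restrictions of $W$ and $W'$ to the level $h_0$ by $E^0,\dots,E^m$. Extend $Z=E^1\oplus\dots\oplus E^{m-1}$ to the slab. For $x$ in the slab and $1\le a\le q$, choose coordinate inclusions $I_{x,a}\colon M^{m-1}\to M^{d-1}$ with disjoint sets of coordinates. For $|\hgt y-h_0|\le L+2$, define $J_y\colon M^{m-1}\otimes\cH_{B'}\to M^{d-1}$ by
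\[
J_y(z\otimes\delta_g\otimes e_a)=R(y,g)\,I_{yg,a}\,Z(y,g)^*z .
\]
This matrix has degree $e$. It is an isometry, since $R$ is diagonal and the points $yg$, $g\in B'$, are distinct. If $g$ is a generator or a prefix of a relator, and both $J_y$ and $J_{yg}$ are defined, then
\begin{equation}\label{eq:intertwine}
\norm{R(y,g)J_{yg}-J_y(Z(y,g)\otimes\lambda(g))}\le\eps\quad\text{on }M^{m-1}\otimes\cH_B.
\end{equation}
Indeed, on the block indexed by $(b,a)$, the two maps are $R(y,gb)I_{ygb,a}$ multiplied on the right by $Z(yg,b)^*$ and by $Z(y,gb)^*Z(y,g)$. These two unitaries differ by at most $\eps$, by Step 1. Different blocks have orthogonal ranges, so \eqref{eq:intertwine} follows.

Put $j(y)=\min(L,\max(0,L+1-|\hgt y-h_0|))$, and define
\[
\widetilde R(y,s)=V(y,s)R(y,s),\qquad V(y,s)=1+J_y\big(1\otimes(v_{j(y)}(s)-1)\big)J_y^*,
\]
with $V(y,s)=1$ when $j(y)=0$. Since $R$ is flat, the holonomy of $\widetilde R$ around a relator based at $y$ is a product of factors $R(y,g)V(yg,s)^{\pm1}R(y,g)^*$, where $g$ runs over prefixes of the relator. By \eqref{eq:intertwine}, each factor is within $O(\eps)$ of
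\[
1+J_y\big(1\otimes(\lambda(g)v_{j(yg)}(s)^{\pm1}\lambda(g)^*-1)\big)J_y^* .
\]
The index $j$ varies by at most one along a relator. So by (i) and (ii) of Lemma \ref{lem:path}, the product is within $O(\eps)$ of $1$. Thus $\widetilde R$ is $O(\eps)$-flat.

On the level $h_0$, put $\iota_y=J_y(1\otimes\xi)$. By \eqref{eq:intertwine} and Lemma \ref{lem:path}(iii),
\begin{equation}\label{eq:parallel}
\widetilde R(y,s)\iota_{ys}=\iota_yZ(y,s)+O(\eps)\qquad(s\in S_\pi).
\end{equation}

\emph{Step 3. The shift.} Let $\sigma$ be the cyclic permutation matrix that carries the summand $E^i$ of $Z\oplus E^m$ to the summand $E^{i-1}$ of $Z\oplus E^0$, for $1\le i\le m$. On the level $h_0$ we have $\norm{\sigma(Z\oplus E^m)\sigma^*-Z\oplus E^0}\le\delta$. Define unitaries of degree $e$ by
\[
\Omega_y=1+(\iota_y\oplus1)(\sigma-1)(\iota_y\oplus1)^*.
\]
By \eqref{eq:parallel}, for $y$ of height $h_0$ and $s\in S_\pi$,
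\begin{equation}\label{eq:shift}
\Omega_y(\widetilde R\oplus W')(y,s)\,\Omega_{ys}^*=(\widetilde R\oplus W)(y,s)+O(\eps).
\end{equation}
Use the labels of $\widetilde R\oplus W$ on edges with both ends at height $\le h_0$, and those of $\widetilde R\oplus W'$ on edges with both ends at height $>h_0$. On a $t$-edge starting at height $h_0$, use $\Omega_y(\widetilde R\oplus W')(y,t)$. The only relators left to check are the $tst^{-1}\alpha(s)^{-1}$ based at height $h_0$. They hold up to $O(\eps)$ by \eqref{eq:shift} and the almost flatness of $\widetilde R\oplus W'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Take $\pi_1,\Lambda,d$ from Lemma \ref{lem:swap}, and put $k=d(2\Lambda+2)$. Define a standard bundle $W$ on $Y$ by
\[
W(y,t)=u,\qquad W(y,s)=u^{-j}w(\alpha^j(s))u^j\qquad(s\in S_\pi,\ j=\hgt y).
\]
Let $W'(y,\cdot)=W(t^{-k}y,\cdot)$ be its translate, which is also standard.

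Start with $W^{\oplus d}$ at height $0$. Apply Lemma \ref{lem:swap} in $d$ disjoint slabs between the heights $0$ and $k$. In the $i$th slab, replace the $i$th summand by $W'$, and let $R$ be the sum of the other summands. At height $k$ we arrive at $(W')^{\oplus d}$, which is the translate by $t^k$ of the bundle at height $0$. We therefore obtain an $O(\eps)$-flat bundle on the finite $G$-set $\ang{t^k}\backslash Y$, and hence a graded $O(\eps)$-representation in a matrix algebra over $M$.
\end{proof}

\section{Proof of Proposition \ref{prop:correct}}\label{sec:correct}

In this section $C$ and all implied constants are absolute.

\subsection{Harmonic functions and averaging operators}

Use polar coordinates $(r,\theta)\in(0,\infty)\times S^2$ about a point $y\in X$, and write $\sh=\sinh r$. A subscript $S$ marks operators on the unit sphere. For $e\in T_yX$, let $\theta_e=\ang{\theta,e}$. Put
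\[
p(r)=r\coth r-1,\qquad \psi=p'=\coth r-r/\sh^2,\qquad \psi_e=\psi(r)\theta_e .
\]
Then $\sh^2\psi'=2p$. So $\psi_e$ is the harmonic function with boundary value $\theta_e$, and $|d\psi_e|\le Ce^{-r}$ when $|e|=1$.

For $\xi\in S^2$, define a function on $X$ with values in $T_\xi S^2$ by
\[
H_\xi=-\nabla_\xi\log(\cosh r-\sh\ang{\xi,\theta}).
\]
For a smooth vector field $\varphi$ on $S^2$, put $H_\varphi=\int_{S^2}\ang{H_\xi,\varphi(\xi)}\,d\xi$.

\begin{lemm}\label{lem:waves}
If $\varphi=\nabla\theta_e$, then $H_\varphi=4\pi\psi_e$. For every $\varphi$,
\[
\int_0^\infty\!\!\int_{S^2}\big(\sh^{-2}|\Delta_SH_\varphi|^2+\sh^2|\partial_rH_\varphi|^2\big)\,d\theta\,dr+\sup_r\int_{S^2}|d_SH_\varphi|^2d\theta\le C\norm\varphi_{L^2}^2 .
\]
\end{lemm}

\begin{proof}
The Busemann function $\beta_\xi=\log(\cosh r-\sh\ang{\xi,\theta})$ has constant Laplacian. So $H_\varphi=\int\beta_\xi\dv\varphi(\xi)\,d\xi$ is harmonic. As $r\to\infty$, $\beta_\xi-r$ decreases to $\log\frac{1-\ang{\xi,\theta}}2$, whose spherical Laplacian is $4\pi\delta_\xi-1$. Hence $H_\varphi$ is the bounded harmonic function with boundary value $4\pi\phi$, where $\Delta_S\phi=\dv\varphi$ and $\int\phi=0$. This proves the first claim, and also $\norm{d_S\phi}_2\le\norm\varphi_2$.

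A spherical harmonic with eigenvalue $-\nu$, where $\nu\ge2$, extends harmonically with a radial factor $a(r)$. This factor increases from $0$ to $1$ and satisfies $(\sh^2a')'=\nu a$. Multiplying the equation by $a'$ and integrating gives
\[
\int\sh^2(a')^2\le\int\sh\cosh r\,(a')^2=\nu/2.
\]
Multiplying it by $a/\sh^2$ and integrating gives
\[
\nu\int a^2/\sh^2\le2\int\coth r\,aa'=1+\int a^2/\sh^2 .
\]
Thus $\nu^2\int a^2/\sh^2\le2\nu$. Now sum over the spherical harmonic expansion of $\phi$.
\end{proof}

Fix a smooth nonincreasing function $\chi_0$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For large $\rho$, put $\chi(r)=\chi_0(r/\rho)$. Let $f=f_r\,dr+f_S$ be a smooth $1$-form with values in a Banach space, where $f_S$ is a form on the unit sphere depending on $r$. With $(e_1,e_2,e_3)$ an oriented orthonormal frame, define operators on $1$-forms by
\begin{align*}
\mathsf Pf(y)(e)&=\int_X\chi\,d\psi_e\wedge*f, &
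\mathsf Qf(y)(e_1)&=\int_X\chi\,f\wedge d\psi_{e_2}\wedge d\psi_{e_3},\\
\mathsf C_rf(y)(e)&=\int_{S^2}f_S\wedge d\theta_e, &
\mathsf Bf&=\int_0^\infty k(r)\,\mathsf C_rf\,dr,
\end{align*}
where
\[
k(r)=\int_r^\infty\big(p(t)\coth r-p(r)\coth t\big)\mu(t)\,dt,\qquad \mu=\chi\psi^2/\sh^2-(\chi\psi\psi')' .
\]
The functions $p$ and $\coth$ solve $a''=2a/\sh^2$ and have Wronskian $1$. Hence $k''-2k/\sh^2=\mu$. Also $|\mu|\le C(1+r)e^{-2r}$, and $k$ vanishes for $r\ge2\rho$. For $r\ge1$ we have $|k|+|k'|\le Cr^2e^{-2r}$. Near $0$ we have $k=t_0/r+O(r)$ and $k'=-t_0/r^2+O(1)$, where
\[
t_0=\int p\mu\,dr=\frac32\int\chi\psi^2\psi'\,dr\in\Big[\frac14,\frac12\Big].
\]
In particular $\int|k|\,\sh\,dr\le C$, so $\mathsf B$ has an absolutely integrable kernel. Put $c_0=4\pi t_0$ and $\curl=*d$.

\begin{lemm}\label{lem:identity}
We have $\curl\mathsf Pf=-\int\chi'\psi\,\mathsf C_rf\,dr$. Moreover, if $\norm{\dv f}\le\eta\min(r,1)$ in polar coordinates about $y$, then
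\[
\norm{(\mathsf Qf+\curl\mathsf Bf-c_0f)(y)}\le C\eta\rho^3 .
\]
\end{lemm}

\begin{proof}
Let $J_i$ and $X_i$ be the infinitesimal rotations and translations at a point. The element $\sum_iJ_iX_i$ of the enveloping algebra is central. It acts on $1$-forms as a nonzero multiple of $\curl$, as one sees by evaluating at that point. Hence $\curl$ commutes with the operators $\mathsf P$ and $\mathsf B$, which are continuous on smooth forms and invariant under $\PSL_2(\bC)$. The first claim now follows from Stokes' theorem:
\[
\mathsf P\curl f(y)(e)=\int\chi\,d\psi_e\wedge df=\int d\chi\wedge d\psi_e\wedge f.
\]

For the second claim, fix $e=e_1$ and put
\[
m(r)=\sh^2\!\int f_r\theta_e\,d\theta,\qquad n(r)=\int\ang{f_S,d\theta_e}\,d\theta,\qquad z(r)=\sh^2\!\int\theta_e\dv f\,d\theta .
\]
Then $z=m'-n$. The tangential part of $\curl f$ is $*_S(\partial_rf_S-d_Sf_r)$, and therefore
\[
\mathsf C_r\curl f(y)(e)=-(n'-2m/\sh^2)=z'-(m''-2m/\sh^2).
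\]
Next, $f\wedge d\psi_{e_2}\wedge d\psi_{e_3}=(\psi^2f_r\theta_e+\psi\psi'\ang{f_S,d\theta_e})\,dr\,d\theta$. Hence
\[
\mathsf Qf(y)(e)=\int\chi(\psi^2m/\sh^2+\psi\psi'n)\,dr=\int\mu m\,dr-\int\chi\psi\psi'z\,dr .
\]
Substitute $\mu=k''-2k/\sh^2$ and integrate by parts twice. Since $m(r)=\frac{4\pi}3r^2f(y)(e)+O(r^3)$, the boundary term at $0$ is $c_0f(y)(e)$. We obtain
\[
\mathsf Qf(y)(e)=c_0f(y)(e)-\mathsf B\curl f(y)(e)-\int(k'+\chi\psi\psi')z\,dr .
\]
The last integral is $O(\eta\rho^3)$, because $\norm z\le C\eta\,\sh^2\min(r,1)$.
\end{proof}

\subsection{A noise that damps the curvature}

For $a\in N$, put $\ad a=a\otimes1-1\otimes a$. Put $\bT(y,y')=T(y,y')\otimes T(y',y)$, so that $\bT(y,y')\#$ is conjugation by $T(y,y')$. For a form $U$ whose values are kernels, we write
\[
d_AU=dU+\ad A\wedge U,\qquad U^y=\bT(y,\cdot)U.
\]
For an $N$-valued $1$-form $f$, we write $f\times U=*(\ad f\wedge U)$. Finally, $\ang{U\wedge U}(e,e')=\ang{U(e),U(e')}-\ang{U(e'),U(e)}$ is the It\^o term of $(U\#dW)\wedge(U\#dW)$.

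\begin{lemm}\label{lem:noise}
Let $\eps$ be small, and put $K=\eps^{-1/20}$. Consider a $G$-connection with $\tau(A)=0$ and $\norm F\le2\eps$. There are a smooth kernel-valued $1$-form $U$ and a smooth $N$-valued $1$-form $b$ such that $U\#dW$ and $b$ are skew-adjoint and equivariant, $\tau(b)=0$, and at every point
\[
\norm U_\wedge\le C,\qquad\norm b\le CK\eps,\qquad\tn{d_AU}\le C\eps,\qquad\norm{d_Ab+\ang{U\wedge U}+KF}\le C\eps^{3/2}.
\]
\end{lemm}

\begin{proof}
Put $\rho=K^2=\eps^{-1/10}$ and $f=*F$. Note that $\tau(f)=*d\tau(A)=0$. Fix a real $\kappa_0\in C_c^\infty(1,2)$ with $\int\kappa_0^2=1/4\pi$, and put $\kappa(t)=\eps^{1/2}\kappa_0(\eps t)$. Let $\vartheta_x(y)\in T_xX$ be the unit vector pointing from $x$ to $y$. Define
\begin{gather*}
U_0(y)(x)=\kappa(d(x,y))\,d_y\vartheta_x(y)\,\bT(y,x),\\
U_1(y)=-\frac K{4c_0}\mathsf P(f^y\times U_0^y)(y),\qquad b(y)=-\frac K{c_0}\mathsf B(f^y)(y),\qquad U=U_0+U_1 .
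\end{gather*}
These formulas use only real kernels invariant under orientation-preserving isometries, parallel transport, and commutators with $f$. So $U\#dW$ and $b$ are smooth, skew-adjoint and equivariant. Also $\tau(b)=0$ and $\norm b\le CK\eps$.

\emph{Step 1. The form $U_0$.} We have $|d_y\vartheta_x|\le C/\sinh d(x,y)$, so $\norm{U_0}_\wedge\le C$. The form $d_y\vartheta_x$ is closed, and $|\kappa'|\le C\eps^{3/2}$. By \eqref{eq:radial} at $x$, the covariant derivative of $\bT(y,x)$ in $y$ is $O(\eps)$. Hence
\begin{equation}\label{eq:U0}
\norm{d_AU_0}_\wedge\le C\eps .
\end{equation}

Now fix $y$. Let $y'=(r,\theta)$ with $r\le2\rho$, and let $x=(t,\xi)$ with $\frac1{2\eps}\le t\le\frac3\eps$. Outside this range of $t$, we have $U_0(y')(x)=0$. The law of cosines reads
\[
\cosh d(x,y')=\cosh t\cosh r-\sinh t\,\sh\ang{\xi,\theta}.
\]
In the hyperboloid model, the component of $\vartheta_x(y')$ along a unit vector $e\perp\xi$ is $\sh\ang{\theta,e}/\sinh d(x,y')$. It follows that
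\[
d_{y'}\vartheta_x=(\sinh t)^{-1}\big(dH_\xi+O(e^{-t+Cr})\big).
\]
Put
\[
\overline U(y')(x)=\frac{\kappa(t)}{\sinh t}\,dH_\xi(y')\,\bT(y,x),\qquad \varpi(x)=\eps^{1/2}e^{-t}1_{[1/2\eps,\,3/\eps]}(t).
\]
Then $\norm\varpi_{L^2(X)}\le C$ and $\overline U(y)=U_0(y)$. We claim that
\begin{equation}\label{eq:shell}
\begin{aligned}
\int_{S^2}\norm{U_0^y(r,\theta)(x)}\,d\theta&\le C(1+r)e^{-r}\varpi(x),\\
\int_{S^2}\norm{(U_0^y-\overline U)(r,\theta)(x)}\,d\theta&\le C\eps\rho\,(1+r)e^{-r}\varpi(x),
\end{aligned}
\end{equation}
with projective norms. The first bound follows from $\cosh d(x,y')\ge\sinh t\,(\cosh r-\sh\ang{\xi,\theta})$ and
\[
\int_{S^2}(\cosh r-\sh\ang{\xi,\theta})^{-1}d\theta=4\pi r/\sh.
\]
For the second, there are three sources of error. Replacing $\bT(y,y')\bT(y',x)$ by $\bT(y,x)$ costs $O(\eps)$, by \eqref{eq:triangle}. Replacing $\kappa(d(x,y'))$ by $\kappa(t)$ changes this factor by $O(\eps^{3/2}\rho)$. The error in $d_{y'}\vartheta_x$ is exponentially small in $1/\eps$.

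Since $|d\psi_e|\le Ce^{-r}$, the first bound in \eqref{eq:shell} gives
\begin{equation}\label{eq:U1}
\norm{U_1}_\wedge\le CK\eps\rho^2=C\eps^{3/4}.
\end{equation}

\emph{Step 2. Covariant derivatives.} Work in the radial gauge at $y$, where $d_A=d$ at the point $y$. For $y''$ near $y$, the transport from any $y'$ to $y''$ is $1+O(\eps\,d(y,y''))$ in this gauge, by \eqref{eq:triangle}. Omitting this transport from the definitions of $U_1(y'')$ and $b(y'')$ therefore changes their derivatives at $y$ by at most $C\eps$ times the bounds obtained above by taking absolute values. Thus
\begin{align}
*d_AU_1(y)&=-\frac K{4c_0}\curl\mathsf P(f^y\times U_0^y)(y)+O(K\eps^2\rho^2),\label{eq:dU1}\\
*d_Ab(y)&=-\frac K{c_0}\curl\mathsf B(f^y)(y)+O(K\eps^2),\label{eq:db}
\end{align}
where the first error is measured in $\norm\cdot_\wedge$.

\emph{Step 3. The curvature created by $U_1$.} Apply the first formula of Lemma \ref{lem:identity} to \eqref{eq:dU1}, and then replace $U_0^y$ by $\overline U$. By \eqref{eq:shell}, this costs $O(K\eps^2\rho^2)$. The component of the remaining term along a unit vector $e$ is
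\[
V(x)=\frac K{4c_0}\,\frac{\kappa(t)}{\sinh t}\,\Theta(H_\xi)\,\bT(y,x),\qquad
\Theta(H)=\int\chi'\psi\,\mathsf C_r(f^y\times dH)(y)(e)\,dr .
\]
The unitary $\bT(y,x)$ cancels in $VV^*$. Therefore
\begin{equation}\label{eq:HS}
\tn V^2\le CK^2\sup_{\zeta}\int_{S^2}\norm{\Theta(H_\xi)^*\zeta}^2d\xi,
\end{equation}
where $\zeta$ ranges over the unit vectors of $L^2(N\overline\otimes N^{\mathrm{op}})$. The integral is the squared Hilbert--Schmidt norm of the map $\varphi\mapsto\Theta(H_\varphi)^*\zeta$ on $L^2$ vector fields.

To estimate it, we write
\[
\mathsf C_r(f^y\times dH)(y)(e)=\int_{S^2}\big(\partial_rH\,\ang{\ad f^y_S,d\theta_e}-\ad f^y_r\,\ang{d_SH,d\theta_e}\big)\,d\theta .
\]
Substitute $\sh^2f_r^y=*_S(d_SA^y_S+A^y_S\wedge A^y_S)$, and integrate the term $d_SA_S^y$ by parts on $S^2$. In the metric of the unit sphere, $f_S^y$ and $A_S^y$ are $O(\eps\sh)$, by \eqref{eq:radial}. Also $\chi'$ is $O(1/\rho)$ and is supported in $[\rho,2\rho]$. We get
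\[
\Theta(H_\varphi)=\int_{[\rho,2\rho]\times S^2}\ang{a,\mathsf L\varphi}\,dr\,d\theta,\qquad
\mathsf L\varphi=\big(\sh\,\partial_rH_\varphi,\ \sh^{-1}d_S\ang{d_SH_\varphi,d\theta_e},\ \rho^{-1/2}d_SH_\varphi\big).
\]
Here $a$ is operator-valued, does not depend on $\varphi$, and satisfies $\norm a\le C(\eps+\eps^2\rho^{1/2})/\rho\le C\eps/\rho$.

By Lemma \ref{lem:waves} and elliptic regularity on $S^2$, the map $\mathsf L$ into $L^2([\rho,2\rho]\times S^2)$ has norm at most $C$. Integration against $a^*\zeta$ has Hilbert--Schmidt norm $\norm{a^*\zeta}_{L^2}\le C\eps\rho^{-1/2}$. So \eqref{eq:HS} gives $\tn V\le CK\eps\rho^{-1/2}=C\eps$. Together with \eqref{eq:U0}, this proves $\tn{d_AU}\le C\eps$.

\emph{Step 4. The It\^o term.} By \eqref{eq:ito}, $\ang{U_0(e),U_0(e')}$ is a scalar that is symmetric in $e,e'$. Hence $\ang{U_0\wedge U_0}=0$. By \eqref{eq:U1}, $\ang{U_1\wedge U_1}=O(\eps^{3/2})$.

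In the cross terms we may replace $U_0^y$ by $\overline U$, at a cost of $O(K\eps^2\rho^3)$ by \eqref{eq:shell}. Put $w=\overline U\#dW$. At $y$ we have $dH_\xi(e)=\nabla\theta_e(\xi)$. So by \eqref{eq:ito}, Lemma \ref{lem:waves} and the normalization of $\kappa$,
\[
w(y)(e)\,c\,w(y')=w(y')\,c\,w(y)(e)=-\tau(c)\,d\psi_e(y')\,dt
\]
for all $c\in N$. Since $\tau(f^y)=0$, it follows that
\[
\big[w(y)(e),\,(\ad f^y\wedge\overline U)\#dW\big]=2f^y\wedge d\psi_e\,dt .
\]
The cross terms of $\ang{U\wedge U}(e_2,e_3)$ are the It\^o terms of
\[
[U_0(e_2)\#dW,\,U_1(e_3)\#dW]-[U_0(e_3)\#dW,\,U_1(e_2)\#dW].
\]
By the preceding identity, each of the two contributes $-\frac K{2c_0}\mathsf Q(f^y)(y)(e_1)$, up to the error already noted. Hence
\[
*\ang{U\wedge U}(y)=-\frac K{c_0}\mathsf Q(f^y)(y)+O(\eps^{3/2}).
\]
Finally, the Bianchi identity and \eqref{eq:radial} give $\norm{\dv f^y}\le C\eps^2\min(r,1)$. Adding \eqref{eq:db} and applying Lemma \ref{lem:identity}, we conclude that
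\[
*(d_Ab+\ang{U\wedge U})=-Kf+O(\eps^{3/2}).\qedhere
\]
\end{proof}

\subsection{The iteration}

Running this noise for time $1/K$ halves the curvature and moves the connection very little.

\begin{lemm}\label{lem:halve}
There is $\eps_0>0$ with the following property. Let $(A,g)$ be a $G$-connection over $M$ with $\tau(A)=0$ and $\norm F\le\eps\le\eps_0$. Then there is a $G$-connection $(A',g)$ over $M*L(\bF_\infty)$ with
\[
\tau(A')=0,\qquad\norm{F'}\le\eps/2,\qquad\norm{A'-A}\le C\eps^{1/40}.
\]
\end{lemm}

\begin{proof}
Divide $[0,1/K]$ into intervals $[t_j,t_{j+1}]$ of a small length $\Delta$, and put $A_0=A$. Suppose that $A_t$ has been defined up to time $t_j$, and that $\norm{F_{t_i}}\le2\eps$ for all $i\le j$. Let $U^j$ and $b^j$ be given by Lemma \ref{lem:noise} for $A_{t_j}$. For $t_j\le t\le t_{j+1}$, put
\[
A_t=A_{t_j}+\int_{t_j}^tU^j\#dW+(t-t_j)b^j .
\]
This is a smooth $G$-connection of trace zero. By the It\^o formula, at each point of $X$,
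\[
dF_t=(d_{A_t}U^j)\#dW+\big(d_{A_t}b^j+\ang{U^j\wedge U^j}\big)dt .
\]
By Lemma \ref{lem:BG}, both $A_t-A_{t_j}$ and $F_t-F_{t_j}$ are $O(\Delta^{1/2})$, uniformly on $X$. So if $\Delta$ is small enough in terms of $\eps$, Lemma \ref{lem:noise} gives
\[
dF_t=-KF_t\,dt+E_t\,dt+V_t\#dW,\qquad\norm{E_t}\le C\eps^{3/2},\quad\tn{V_t}\le C\eps
\]
on $[0,t_{j+1}]$. Solving this linear equation and applying Lemma \ref{lem:BG} to $\int e^{Ku}V_u\#dW_u$, we find
\[
\norm{F_t}\le e^{-Kt}\eps+C\eps^{3/2}+C\eps K^{-1/2}.
\]
For small $\eps_0$, this is at most $2\eps$, so the induction continues. At $t=1/K$ it is at most $\eps/2$. Put $A'=A_{1/K}$. One more application of Lemma \ref{lem:BG} gives $\norm{A'-A}\le CK^{-1/2}+C\eps\le C\eps^{1/40}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:correct}]
For small $\eps$, Lemma \ref{lem:smooth} gives a $G$-connection over $M\oplus\overline M$ with trace zero and $\norm F\le\eps_0$. Apply Lemma \ref{lem:halve} repeatedly, with a new free noise each time. We get $G$-connections $(A_j,g)$ over $(M\oplus\overline M)*L(\bF_\infty)$ with
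\[
\norm{F_j}\le2^{-j}\eps_0,\qquad\sum_j\norm{A_{j+1}-A_j}<\infty .
\]
Their parallel transports converge in norm to unitaries $T(y,y')$ of degree $e$. These are equivariant, and $T(x,y)T(y,z)=T(x,z)$ by \eqref{eq:triangle}. Fix $o\in X$, and put $v_\gamma=T(o,\gamma o)g_\gamma(o)$. Then
\[
v_\gamma v_{\gamma'}=T(o,\gamma o)\,T(\gamma o,\gamma\gamma'o)\,g_\gamma(\gamma'o)\,g_{\gamma'}(o)=v_{\gamma\gamma'} .
\]
Since $v_\gamma$ has degree $\gamma$, its trace vanishes for $\gamma\ne e$. So $v$ extends to an embedding of $L(G)$.
\end{proof}

\section{Finite index subgroups, amplification, and strong $1$-boundedness}\label{sec:end}

If $G_0\le G$ has index $k$, then inducing the regular representation embeds $L(G)$ in $\bM_k(L(G_0))$. By item \ref{f:amp} of Section \ref{sec:facts}, embeddability in $L(\bF_\infty)$ therefore passes from $G_0$ to $G$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
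By Selberg's lemma and Agol's virtual fibering theorem \cite{Agol}, $G$ has a finite index subgroup that is the fundamental group of a closed orientable hyperbolic $3$-manifold fibering over the circle. So we may assume that $G=\pi\rtimes\bZ$ is such a group.

Take $\eps$ from Proposition \ref{prop:correct}. By Proposition \ref{prop:approx}, some $M=\bM_k(L(\pi*\bZ))$ contains a graded $\eps$-representation of $G$. Since $\overline M\cong M$, Proposition \ref{prop:correct} gives
\[
L(G)\hookrightarrow(M\oplus\overline M)*L(\bF_\infty)\hookrightarrow\bM_{2k}\big(L(\pi)*L(\bZ)\big)*L(\bF_\infty).
\]
By items \ref{f:amp} and \ref{f:surface} of Section \ref{sec:facts}, the last algebra embeds in $L(\bF_\infty)\subseteq L(\bF_2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
In the first case, we may pass to a finite index subgroup and assume that $G$ is torsion-free and non-elementary; the elementary groups are amenable. By a theorem of Brooks \cite{Brooks}, some quasiconformal deformation of $G$ lies in a cocompact lattice, and Theorem \ref{thm:main} applies.

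In the second case, by prime decomposition and geometrization, $G$ is a free product of finite groups, copies of $\bZ$, and cocompact lattices in $\PSL_2(\bC)$. The algebra of each free factor embeds in $L(\bF_\infty)$, and hence so does $L(G)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entropy}]
The group $G$ is icc, nonamenable, finitely presented and residually finite, and $\beta_1^{(2)}(G)=0$ \cite{Dodziuk}. Theorem \ref{thm:main} and item \ref{f:PT} of Section \ref{sec:facts} give $h(L(G))>0$, and item \ref{f:finite} gives $h(L(G))<\infty$. By item \ref{f:scale}, $L(G)^t\not\cong L(G)$ for $t\neq1$. Finally, interpolated free group factors have infinite $1$-bounded entropy.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

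\bibitem{BC} S. Belinschi and M. Capitaine, \emph{Strong convergence of tensor products of independent G.U.E. matrices}, arXiv:2205.07695.

\bibitem{Berg} I. D. Berg, \emph{On approximation of normal operators by weighted shifts}, Michigan Math. J. \textbf{21} (1974), 377--383.

\bibitem{BS} P. Biane and R. Speicher, \emph{Stochastic calculus with respect to free Brownian motion and analysis on Wigner space}, Probab. Theory Related Fields \textbf{112} (1998), 373--409.

\bibitem{BoC} C. Bordenave and B. Collins, \emph{Norm of matrix-valued polynomials in random unitaries and permutations}, arXiv:2304.05714.

\bibitem{Brooks} R. Brooks, \emph{Circle packings and co-compact extensions of Kleinian groups}, Invent. Math. \textbf{86} (1986), 461--469.

\bibitem{CGM} A. Connes, M. Gromov and H. Moscovici, \emph{Conjecture de Novikov et fibr\'es presque plats}, C. R. Acad. Sci. Paris S\'er. I \textbf{310} (1990), 273--277.

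\bibitem{Dab} Y. Dabrowski, \emph{A non-commutative path space approach to stationary free stochastic differential equations}, arXiv:1006.4351.

\bibitem{DE} M. Dadarlat and S. Eilers, \emph{On the classification of nuclear $C^*$-algebras}, Proc. London Math. Soc. \textbf{85} (2002), 168--210.

\bibitem{Dodziuk} J. Dodziuk, \emph{$L^2$ harmonic forms on rotationally symmetric Riemannian manifolds}, Proc. Amer. Math. Soc. \textbf{77} (1979), 395--400.

\bibitem{Gab} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{95} (2002), 93--150.

\bibitem{Handelman} D. Handelman, \emph{$K_0$ of von Neumann and AF $C^*$ algebras}, Quart. J. Math. Oxford \textbf{29} (1978), 427--441.

\bibitem{Hayes18} B. Hayes, \emph{1-bounded entropy and regularity problems in von Neumann algebras}, Int. Math. Res. Not. (2018), 57--137.

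\bibitem{Hayes22} B. Hayes, \emph{A random matrix approach to the Peterson--Thom conjecture}, Indiana Univ. Math. J. \textbf{71} (2022), 1243--1297.

\bibitem{HJKE} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, \emph{Property (T) and strong 1-boundedness for von Neumann algebras}, J. Inst. Math. Jussieu (2025).

\bibitem{Jung} K. Jung, \emph{Strongly 1-bounded von Neumann algebras}, Geom. Funct. Anal. \textbf{17} (2007), 1180--1200.

\bibitem{Kas} G. Kasparov, \emph{Lorentz groups: $K$-theory of unitary representations and crossed products}, Dokl. Akad. Nauk SSSR \textbf{275} (1984), 541--545.

\bibitem{Naimark} M. A. Naimark, \emph{Linear representations of the Lorentz group}, Pergamon Press, 1964.

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

\bibitem{OAI} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 2026.

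\bibitem{Ozawa} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. \textbf{192} (2004), 111--117.

\bibitem{OP} N. Ozawa and S. Popa, \emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. \textbf{172} (2010), 713--749.

\bibitem{Schroder} H. Schr\"oder, \emph{On the homotopy type of the regular group of a $W^*$-algebra}, Math. Ann. \textbf{267} (1984), 271--277.

\bibitem{Shl21} D. Shlyakhtenko, \emph{Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly 1-bounded}, J. Operator Theory \textbf{85} (2021), 217--228.

\bibitem{ShlF} D. Shlyakhtenko, \emph{On the $\mathrm{II}_1$ factors of Fuchsian groups}, arXiv:2609.11074.

\bibitem{ShlB} D. Shlyakhtenko, \emph{Vanishing of the first $L^2$-Betti number and $W^*$-equivalence}, arXiv:2612.45955.

\bibitem{Subag} E. Subag, \emph{Following the ground states of full-RSB spherical spin glasses}, Comm. Pure Appl. Math. \textbf{74} (2021), 1021--1044.

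\bibitem{Voi76} D. Voiculescu, \emph{A non-commutative Weyl--von Neumann theorem}, Rev. Roumaine Math. Pures Appl. \textbf{21} (1976), 97--113.

\bibitem{Voi90} D. Voiculescu, \emph{Circular and semicircular systems and free product factors}, Progr. Math. \textbf{92}, Birkh\"auser, 1990, 45--60.

\bibitem{Voi96} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory III}, Geom. Funct. Anal. \textbf{6} (1996), 172--199.

\bibitem{Limit} \emph{Von Neumann algebras of limit groups and free complementation}, arXiv:2612.29318.

\end{thebibliography}

\end{document}
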